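\documentclass[12pt]{amsart}

\usepackage{mathpazo}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\K}{\mathbb{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Isometrically homogeneous spaces]{Banach's homogeneous space problem and isometry classes of subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By results of Gowers and of Komorowski and Tomczak-Jaegermann, a Banach space isomorphic to all its infinite-dimensional subspaces is isomorphic to $\ell_2$. We prove the isometric counterpart in a strong form: a space which is not isometric to a Hilbert space has continuum many subspaces with mutual Banach-Mazur distances greater than $1$. We also bound the distance of a homogeneous space to $\ell_2$ by a power of its homogeneity constant.
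\end{abstract}
\maketitle

A Banach space is called \emph{homogeneous} if it is isomorphic to each of its subspaces. (Spaces and subspaces are complete and, unless stated otherwise, infinite-dimensional; the scalar field $\K$ is $\R$ or $\C$.) Banach asked whether every such space is isomorphic to $\ell_2$. The affirmative answer was obtained by combining theorems of W.~T.~Gowers \cite{gowers1,gowers2}, of W.~T.~Gowers and B.~Maurey \cite{gm}, and of R.~Komorowski and N.~Tomczak-Jaegermann \cite{ktj1}.

G.~Godefroy then asked how many different subspaces a non-Hilbertian space must have (see \cite{crf}). V.~Ferenczi and C.~Rosendal \cite{fr} studied this question in the Effros-Borel structure, and conjectured that eventual equality $E_0$ of binary sequences is always Borel reducible to isomorphism of subspaces. For results in this direction, see \cite{anisca,cuellar,crf,rk}.

Some isomorphic theorems on classes of Banach spaces have isometric versions which can be reached by the same constructions. O.~Kurka \cite{kurka} showed this for the strong boundedness of the classes of reflexive spaces and of spaces with a separable dual. The homogeneous space theorem is different. None of the results above says anything about an equivalent norm on $\ell_2$, and, by the solution of the distortion problem, such a norm can keep every subspace far from being Hilbert (see \cite{os,gm}). Our main result answers the isometric forms of the questions of Banach and Godefroy, and makes the isomorphic theorem quantitative. The Banach-Mazur distance is denoted by $d$.

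\begin{theorem} \label{thmmain}
Let $X$ be a separable Banach space.

{\rm (1)} If $X$ is not isometric to $\ell_2$, then there is a Borel map $\alpha \mapsto X_\alpha$ from $2^{\N}$ to the subspaces of $X$ such that $d(X_\alpha,X_\beta)>1$ whenever $\alpha \neq \beta$.

{\rm (2)} If $d(Y,Z) \leq K$ for all subspaces $Y,Z$ of $X$, then $d(X,\ell_2) \leq CK^{17}$, where $C$ is an absolute constant.
\end{theorem}

We single out the basic consequence of part (1).

\begin{corollary} \label{corhom}
A Banach space which is isometric to all its subspaces is isometric to $\ell_2$. More generally, a Banach space which has fewer than continuum many separable subspaces up to isometry is a Hilbert space.
\end{corollary}

We know of no earlier proof of this corollary, nor of an earlier bound for $d(X,\ell_2)$ in terms of $K$. We do not know whether $CK^{17}$ can be replaced by a function which tends to $1$ as $K \to 1$.

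Part (1) cannot be improved to a reduction of $E_0$ to isometry. Indeed, a subspace of $\ell_2 \oplus_\infty \K$ is isometric either to the whole space (put $\tau=\infty$) or to $\ell_2$ with the norm $\max(\Vert x\Vert_2,\tau|x_1|)$ for some $\tau \geq 1$. The longest segments in its unit sphere have length $2\sqrt{1-\tau^{-2}}$, so $\tau$ is a complete real invariant.

The proof of (1) rests on the following isometric counterpart of the theorem of Komorowski and Tomczak-Jaegermann. A seminorm is called \emph{Hilbertian} if it satisfies the parallelogram law.

\begin{theorem} \label{thmpencil}
Let $Z$ be a complex Banach space. Every finite-dimensional subspace of $Z$ has a $1$-unconditional basis if and only if
$$ \Vert z \Vert = \varphi(q_1(z),q_2(z)), \quad z \in Z, $$
for two Hilbertian seminorms $q_1,q_2$ and a $1$-unconditional norm $\varphi$ on $\R^2$.
\end{theorem}

We now fix the terminology. The set of subspaces of $X$ carries the \emph{Effros-Borel structure}, generated by the sets $\{Y : Y \cap U \neq \emptyset\}$ with $U$ open (see \cite{bossard}). Two spaces are \emph{almost isometric} if their distance is $1$. Unconditional constants refer to multiplication of the coordinates by scalars from $\K$ of modulus at most $1$. Euclidean norms are written $|\cdot|$, and $C$ stands for absolute constants which may change from line to line.

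For a finite-dimensional space $F$, let $u(F)$ be the infimum of the numbers $\Lambda$ for which the identity of $F$ is the sum of a finite or infinite sequence of rank-one operators $A_j$ with
\begin{equation} \label{equ}
\sum_j |g(A_jx)| \leq \Lambda \Vert g\Vert \Vert x\Vert, \quad x \in F, \; g \in F^*.
\end{equation}
This is the local unconditional constant of Y.~Gordon and D.~R.~Lewis \cite{gl}. Clearly $u(F) \leq d(F,F')u(F')$. If $F$ is $\lambda$-complemented in $Y$ and $U$ has a $\kappa$-unconditional basis, then expansion in this basis gives
\begin{equation} \label{eqcompl}
u(F) \leq \lambda\, \kappa\, d(Y,U).
\end{equation}

A \emph{norming pair} is a pair $(x,g)$ with $\Vert x\Vert=\Vert g\Vert=g(x)=1$. An operator $A$ on a finite-dimensional complex space $G$ is \emph{hermitian} if $g(Ax)$ is real for every norming pair. Equivalently, $e^{itA}$ is an isometry for every real $t$ (see \cite{bd}). We equip $G$ with an inner product invariant under its isometry group, so that hermitian operators are self-adjoint. A vector $y \neq 0$ is \emph{hermitian} if the orthogonal projection $p_y$ onto $\C y$ is hermitian. An orthogonal basis consisting of hermitian vectors is $1$-unconditional.

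We call $X$ \emph{po} \emph{or}\ignorespaces, or more precisely \emph{poor in subspaces}, if it is separable and has no family $(X_\alpha)$ as in Theorem~\ref{thmmain}(1). We call $X$ \emph{$K$-reproducing} if each of its subspaces contains a subspace $Y$ which admits a non-surjective operator $T:Y\to Y$ with
\begin{equation} \label{eqT}
K^{-1}\Vert y\Vert \leq \Vert Ty\Vert \leq \Vert y\Vert, \quad y \in Y.
\end{equation}

The first lemma draws two conclusions from poverty. Category arguments like the one in (b) are used in \cite{fr}.

\begin{lemma} \label{lempoor}
Let $X$ be poor in subspaces.

{\rm (a)} Let $F \subset X$ be finite-dimensional, $(w_k)$ a basic sequence in $X$, and $\varepsilon>0$. Then $F$ is $(1+\varepsilon)$-complemented in a subspace of $X$ which is almost isometric to a block subspace of $(w_k)$.

{\rm (b)} $X$ is $K$-reproducing for every $K>1$.
\end{lemma}

\begin{proof}
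(a) Put $n=\dim F$ and choose a finite-dimensional space $V \subset X$ containing $F$ and $w_1,\dots,w_{n+1}$. There is a finite-codimensional subspace which meets $V$ only at $0$ and whose elements $z$ satisfy $\Vert x\Vert \leq (1+\varepsilon)\Vert x+z\Vert$ for all $x \in F$. It contains a block subspace $Z$ of $(w_k)_{k>n}$.

Since $\dim V>n$, a basis of $F$ can be joined to $(w_1,\dots,w_n)$ by a continuous path of linearly independent $n$-tuples in $V$. Let $F_t$, $0\leq t\leq 1$, be their spans and put $Y_t=F_t\oplus Z$. The map $t \mapsto Y_t$ is Borel. Moreover $d(Y_s,Y_t) \to 1$ as $s \to t$, so $d(Y_t,Y_0)$ is continuous in $t$.

Suppose that $D=d(Y_1,Y_0)>1$. For $s \in [1,D]$, let $t(s)$ be the least $t$ with $d(Y_t,Y_0)=s$. The function $t(s)$ is increasing, and $d(Y_{t(s)},Y_{t(s')}) \geq s'/s$ for $s<s'$. This gives a family as in Theorem~\ref{thmmain}(1), a contradiction. Hence $D=1$, and $Y_0$ is the required subspace.

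(b) Take a basic sequence $(e_n)$ in a given subspace, and let $Y_A$ be the closed span of $\{e_n : n \in A\}$ for infinite $A \subset \N$. The map $A \mapsto Y_A$ is Borel, and $d(Y_A,Y_B)=1$ defines an analytic equivalence relation. By Mycielski's theorem \cite[(19.1)]{kechris}, this relation is not meager. By the Kuratowski-Ulam theorem, one of its classes is comeager in a basic open set $\{A : A \cap [1,n]=s\}$.

Consider sequences $\sigma=(\sigma_k)_{k>n}$ with values in $\{0,1,2\}$. The maps sending $\sigma$ to $A=s\cup\{k:\sigma_k\geq 1\}$ and to $B=s\cup\{k:\sigma_k=2\}$ are continuous and open. So, for a generic $\sigma$, both sets belong to that class and $B \subsetneq A$. Thus $Y_A$ is almost isometric to its proper subspace $Y_B$.
\end{proof}

The next lemma combines the Fredholm index argument of \cite{gm} with Gowers' proof of his dichotomy, keeping track of the constants. We use the following theorem of Gowers \cite{gowers1,gowers2}.

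\emph{Let $\Sigma$ be a set of finite normalized block sequences in a space with a basis, and let $\delta_i>0$. Suppose that every block subspace contains a member of $\Sigma$. Then there is a block subspace $Y$ in which the second player wins the following game. At move $i$, the first player chooses a block subspace of $Y$ and the second player chooses a normalized block $x_i$ in it. The second player wins if, at some move $n$, there is $(x'_1,\dots,x'_n) \in \Sigma$ with $\Vert x_i-x'_i\Vert \leq \delta_i$ for all $i \leq n$.}

\begin{lemma} \label{lemunc}
{\rm (a)} A $K$-reproducing space contains a $4K$-unconditional basic sequence.

{\rm (b)} Let $X$ be $K$-reproducing for every $K>1$ and let $\varepsilon>0$. Then $X$ contains a $(1+\varepsilon)$-unconditional basic sequence. If $X$ is real, it also has a subspace which is $(1+\varepsilon)$-isomorphic to a complex Banach space regarded as a real one.
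\end{lemma}

\begin{proof}
Let $T$ be non-surjective and satisfy \eqref{eqT}, and let $\omega \in \K$, $|\omega|=1$. The operator $T$ is upper semi-Fredholm with negative, possibly infinite, index, while $T-r\omega$ is invertible for large $r$. The index is locally constant, so $T-r\omega$ fails to be upper semi-Fredholm for some $r>0$. By \eqref{eqT}, $r \in [1/K,1]$. Hence (see \cite[Section 2.c]{lt})
\begin{equation} \label{eqeigen}
\text{for every $\eta>0$, $T-r\omega$ has norm at most $\eta$ on some subspace.}
\end{equation}

Let $\omega \in \K$ be a primitive $m$-th root of unity, $m \geq 2$. Applying \eqref{eqeigen} to the powers of $\omega$, we obtain numbers $\lambda_j=r_j\omega^j$ and subspaces $U_j$, $1 \leq j \leq m$, on which $T-\lambda_j$ is as small as we wish. Let $p$ be the polynomial of degree less than $m$ with $p(\lambda_j)=\omega^j$. Let $\kappa_m(K)$ be the supremum of the sum of the moduli of its coefficients over all $r_1,\dots,r_m \in [1/K,1]$. Then $\Vert p(T)\Vert \leq \kappa_m(K)$, and $\kappa_m(K) \to 1$ as $K \to 1$. Moreover $\kappa_2(K) \leq K$, since $(2+|r_1-r_2|)/(r_1+r_2) \leq 1/\min(r_1,r_2)$.

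For a fixed polynomial $q$, the norm of $q(T)-q(\lambda_j)$ on $U_j$ is $O(\eta)$. Taking for $q$ the Lagrange polynomials of the points $\lambda_j$, we see that $\sum\Vert u_j\Vert$ is bounded by a multiple of $\Vert\sum u_j\Vert$ for $u_j \in U_j$, uniformly for small $\eta$. Taking $q=p$, we conclude that, for any $M>\kappa_m(K)$, every subspace of $X$ contains subspaces $U_1,\dots,U_m$ with
\begin{equation} \label{eqroots}
\Big\Vert \sum_{j=1}^m \omega^j u_j \Big\Vert \leq M \Big\Vert \sum_{j=1}^m u_j \Big\Vert, \quad u_j \in U_j.
\end{equation}
We may assume that $X$ has a basis. Every subspace of a block subspace contains an arbitrarily small perturbation of a further block subspace. As the sum of the $U_j$ is topologically direct, \eqref{eqroots} can therefore be achieved, inside any block subspace, with block subspaces $U_j$.

Fix $M'>M$. Let $\Sigma$ consist of the finite normalized block sequences $(x_i)$ such that $\Vert\sum\omega^i a_ix_i\Vert>M'\Vert\sum a_ix_i\Vert$ for some scalars $a_i$. Suppose that every block subspace contains a member of $\Sigma$. Apply Gowers' theorem with $\sum\delta_i$ small in terms of $M$, $M'$ and the basis constant. Choose $U_1,\dots,U_m$ in the resulting subspace $Y$, and let the first player play $U_j$ at the moves $i \equiv j \pmod m$. The winning outcome contradicts \eqref{eqroots}.

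So there is a normalized block sequence $(z_n)$ whose span contains no member of $\Sigma$. Put $y_n=z_{mn}$. By inserting some of the other vectors $z_i$ with zero coefficients, we can give each $y_n$ any prescribed position modulo $m$. Hence
$$ \Big\Vert \sum \omega^{k_n}a_ny_n \Big\Vert \leq M' \Big\Vert \sum a_ny_n \Big\Vert $$
for all integers $k_n$ and all finitely supported $(a_n)$. Part (a) follows with $m=2$ and $M'=2K$, by separating real and imaginary parts of multipliers. The first assertion of (b) follows with $K$ close to $1$, and with $m=2$ in the real case and $m$ large in the complex case.

Finally, let $X$ be real. Equip the complexification of $Y$ with the norm $\Vert z\Vert=\sup_t\Vert\re(e^{it}z)\Vert$. The extension of $T$ is non-surjective and satisfies \eqref{eqT}. Put $\theta=2\pi/m$ and apply \eqref{eqeigen} with $\omega=e^{i\theta}$. For $z$ in the resulting complex subspace,
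$$ \Vert\re(e^{i\theta}z)\Vert \geq \Vert\re(re^{i\theta}z)\Vert \geq K^{-1}\Vert\re z\Vert-\eta\Vert z\Vert. $$
There is $j \in \{1,\dots,m\}$ with $\Vert\re(e^{ij\theta}z)\Vert \geq (1-\theta)\Vert z\Vert$. Starting from $e^{ij\theta}z$ and using the last inequality $m-j$ times, we obtain
$$ \big(K^{-m}(1-\theta)-m\eta\big)\Vert z\Vert \leq \Vert\re z\Vert \leq \Vert z\Vert. $$
It remains to choose $m$, $K$ and $\eta$, in this order.
\end{proof}

The following facts about hermitian vectors belong to the theory of N.~J.~Kalton and G.~V.~Wood \cite{kw}; for rank-one operators with a positive numerical range, see also \cite{kr}. We give proofs because we need to pass from real to complex scalars.

\begin{lemma} \label{lemherm}
Let $G$ be a finite-dimensional complex space such that $u(G)=1$, where $u$ is computed either over $\C$ or over $\R$. Then every orthogonal family of hermitian vectors extends to an orthogonal basis of hermitian vectors. In particular, $G$ has a $1$-unconditional basis.
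\end{lemma}

\begin{proof}
Take decompositions satisfying \eqref{equ} with $\Lambda \to 1$. The sums $\sum\Vert A_j\Vert$ are bounded, as one sees by testing \eqref{equ} on an Auerbach basis. Hence the measures $\sum\Vert A_j\Vert\delta_{A_j/\Vert A_j\Vert}$, which live on the compact set of rank-one operators of norm one, have a weak$^*$ cluster point $\mu$. It satisfies
$$ \int A\,d\mu(A)=\mathrm{Id}, \qquad \int|g(Ax)|\,d\mu(A) \leq \Vert g\Vert\Vert x\Vert. $$
So the ranges of the operators $A \in \operatorname{supp}\mu$ span $G$, and $g(Ax) \geq 0$ for every such $A$ and every norming pair.

Over $\C$, this says that $A$ is hermitian. Over $\R$, write $Ax=\re f(x)\,y$ with a complex functional $f$. If $(x,g)$ is a complex norming pair, then $(e^{it}x,\re(e^{-it}g))$ is a real one, so
$$ \re\big(e^{it}f(x)\big)\,\re\big(e^{it}\overline{g(y)}\big) \geq 0, \quad t \in \R. $$
This forces $f(x)g(y) \geq 0$, so $x \mapsto f(x)y$ is hermitian. A hermitian operator with range $\C y$ is a real multiple of $p_y$. In both cases, therefore, $G$ is spanned by hermitian vectors.

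Let $y,y'$ be hermitian vectors and put $p=p_y$. The average of the hermitian operators $e^{itp}p_{y'}e^{-itp}$ over $t \in [0,2\pi]$ equals $pp_{y'}p+(1-p)p_{y'}(1-p)$. The first term is a real multiple of $p$, so the second is hermitian. Thus $(1-p)y'$ is hermitian or zero, and the Gram-Schmidt procedure completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmpencil}]
If the norm has the stated form, then $q_1^2$ and $q_2^2$ can be diagonalized simultaneously on any finite-dimensional subspace. This gives a $1$-unconditional basis.

For the converse, it suffices to represent the norm of each finite-dimensional $E \subset Z$ in this form with $\varphi(1,0)=\varphi(0,1)=1$. Indeed, such norms $\varphi$ form a compact set and $q_1,q_2 \leq \Vert\cdot\Vert$, so we can take a limit along an ultrafilter refining the order filter of the finite-dimensional subspaces.

\emph{Step 1: adding a Euclidean plane.} Choose a finite-codimensional subspace whose elements $z$ satisfy $\Vert x\Vert \leq 2\Vert x+z\Vert$ for $x \in E$. By Dvoretzky's theorem, it contains almost isometric copies of every $\ell_2^n$. By concentration of measure, a given number of $2$-Lipschitz functions on the sphere of $\ell_2^n$ are almost constant on the sphere of a common two-dimensional subspace, provided that $n$ is large (see \cite{ms}). Apply this to the functions $h \mapsto \Vert x+sh\Vert$, where $(x,s)$ runs through finer and finer nets of $B_E\times[0,1]$.

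In the limit, we obtain a norm on $\widetilde E=E\oplus\C^2$ which extends the norm of $E$ and the Euclidean norm of $\C^2$, and for which $\Vert x+h\Vert$ depends only on $x$ and $|h|$. The space $\widetilde E$ embeds into $Z$ with constants arbitrarily close to $1$. Hence Lemma~\ref{lemherm} applies to all its subspaces.

The unit vectors $h_1,h_2$ of $\C^2$ are hermitian in $\widetilde E$, and are orthogonal to each other and to $E$. Completing them as in Lemma~\ref{lemherm}, we find a normalized basis $e_1,\dots,e_N$ of $E$ and a normalized $1$-unconditional norm $\nu$ on $\R^{N+1}$ such that
$$ \Big\Vert \sum_{j=1}^N x_je_j+h \Big\Vert=\nu(|h|,|x_1|,\dots,|x_N|). $$
For almost every $r=(r_0,\dots,r_N) \in (0,\infty)^{N+1}$, we can define
$$ w(r)=(w_0,\dots,w_N), \qquad w_j=\partial_j\nu(r)/r_j \geq 0. $$
For $0<\delta\leq 1/4$, put $R_\delta=\{r : r_0>\delta(r_1+\dots+r_N)\}$. Let $W_\delta$ be the smallest linear space which contains $w(r)$ for almost every $r \in R_\delta$. We shall prove that $\dim W_\delta \leq 2$.

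Note that no coordinate $w_j$ vanishes identically on $W_\delta$. Indeed, $r_j \leq \nu(r)=\sum_k r_k\partial_k\nu(r)$ and $\partial_k\nu \leq 1$. So $w_j>0$ when $r_j>\sum_{k\neq j}r_k$, and this happens on a non-empty open part of $R_\delta$.

\emph{Step 2: a linear relation.} Put $c(x)=\delta\sum x_j$ and consider the hyperplane
$$ G=\{x+c(x)h_1+\zeta h_2 : x \in E,\ \zeta \in \C\}. $$
The vector $h_2$ is hermitian in $G$, and its orthogonal complement there is given by $\zeta=0$. By Lemma~\ref{lemherm}, $E$ has a basis $\mathcal Y$ such that, for each $y \in \mathcal Y$, the vector $\hat y=y+c(y)h_1$ is hermitian in $G$. Fix $y \in \mathcal Y$. The projection $p_{\hat y}$ vanishes at $h_2$, so there is $a \in \C^N\setminus\{0\}$ with
$$ p_{\hat y}\big(x+c(x)h_1+\zeta h_2\big)=\Big(\sum_j\overline{a_j}x_j\Big)\hat y. $$

Let $\nu$ be differentiable at $r \in R_\delta$ and let $w=w(r)$. Take any $x \in E$ with $|x_j|=r_j$ for all $j$. Since $|c(x)|<r_0$, we can choose $\zeta$ so that $h=c(x)h_1+\zeta h_2$ has length $r_0$. The functional
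$$ x'+h' \mapsto \sum_{j=1}^N w_j\overline{x_j}x'_j+w_0\langle h',h\rangle $$
has norm one and attains its norm at $x+h \in G$. Its value at $\hat y$ is $\sum_k b_k\overline{x_k}$, where
$$ b_k=w_ky_k+\delta c(y)w_0. $$
As $p_{\hat y}$ is hermitian, $(\sum_j\overline{a_j}x_j)(\sum_k b_k\overline{x_k})$ is real. This holds for all choices of the arguments of $x_1,\dots,x_N$. Comparing Fourier coefficients, we get
$$ \overline{a_j}b_k=a_k\overline{b_j} \quad (j \neq k), \qquad \sum_j r_j^2\im(\overline{a_j}b_j)=0. $$

Thus $b$ vanishes off the support of $a$, and $b_k/a_k$ is the conjugate of $b_j/a_j$ for distinct $j,k$ in this support. If the support has one element or at least three elements, it follows that $b$ is a real multiple of $a$. If it equals $\{j,k\}$, the same follows unless $r_j|a_j|=r_k|a_k|$, which is a null set of points $r$. The condition $b \in \R a$ is linear in $w$, so it holds throughout $W_\delta$. Consequently, there is a real linear functional $\lambda$ on $W_\delta$, depending on $y$, such that
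\begin{equation} \label{eqrel}
y_jw_j+\delta c(y)w_0=a_j\lambda, \quad j=1,\dots,N,
\end{equation}
where the coordinates $w_j$ are now regarded as functionals on $W_\delta$.

\emph{Step 3: the dimension of $W_\delta$.} If some $y \in \mathcal Y$ has no zero coordinate, then \eqref{eqrel} expresses every $w_j$ through $w_0$ and $\lambda$, so $\dim W_\delta \leq 2$.

Suppose that every $y \in \mathcal Y$ has a zero coordinate. Let $J$ be the set of $j \geq 1$ for which $w_j$ is a multiple of $w_0$, and consider $y \in \mathcal Y$. If $c(y) \neq 0$, then \eqref{eqrel} at a zero coordinate of $y$ shows that $\lambda$ is a multiple of $w_0$, so $y$ is supported by $J$. If $c(y)=0$, then \eqref{eqrel} shows that the non-zero functionals $w_j$, $j \in \operatorname{supp}y$, are proportional, so $y$ is supported by $J$ or by its complement. In every case $\sum_{j\notin J}y_j=0$. Since $\mathcal Y$ spans $E$, we conclude that $J=\{1,\dots,N\}$, and so $\dim W_\delta=1$.

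\emph{Step 4: the representation.} The spaces $W_\delta$ increase as $\delta$ decreases. Their union $W$ has dimension at most $2$, is spanned by non-negative vectors, and contains $w(r)$ for almost every $r$. The function
$$ \Phi(s)=\nu(\sqrt{s_0},\dots,\sqrt{s_N}) $$
is locally Lipschitz on the open positive orthant, and its gradient lies in $W$ almost everywhere. So $\Phi$ is constant on segments orthogonal to $W$. By continuity, this remains true in the closed orthant.

If $\dim W=1$, then $E$ is Euclidean by homogeneity, and we take $q_2=0$. Otherwise, let $\alpha,\beta$ generate the two extreme rays of the cone of non-negative vectors in $W$. By extremality, neither of their supports contains the other. After scaling, there are thus indices $j,k$ with $\alpha_j=\beta_k=1$ and $\alpha_k=\beta_j=0$. Let $\varphi$ be the restriction of $\nu$ to the coordinates $j,k$. Since $\Phi(s)$ depends only on $\langle\alpha,s\rangle$ and $\langle\beta,s\rangle$, we have
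$$ \Vert x\Vert=\varphi\Big(\big(\textstyle\sum_{l\geq 1}\alpha_l|x_l|^2\big)^{1/2},\big(\sum_{l\geq 1}\beta_l|x_l|^2\big)^{1/2}\Big), \quad x \in E. \qedhere $$
\end{proof}

Two more lemmas are needed for the quantitative statement. The first is a finite-dimensional form of the constructions with two-dimensional decompositions in \cite{ktj1,ktj2}. If $G$ is $\K^n$ with a $1$-unconditional norm, then $G(\ell_2^m)$ denotes $(\ell_2^m)^n$ with the norm $\Vert(|z_1|,\dots,|z_n|)\Vert_G$.

\begin{lemma} \label{lemthree}
Let the unit vector basis of $G=\K^n$ be normalized and $1$-unconditional. If $u(F) \leq \Lambda$ for every subspace $F$ of $G(\ell_2^{3n^2})$, then
$$ (C\Lambda)^{-1}|\alpha| \leq \Vert\alpha\Vert_G \leq C\Lambda|\alpha|, \quad \alpha \in G. $$
\end{lemma}

\begin{proof}
Let $I=\{1,\dots,n\}^3$. For $a \in \K^I$ and $l=1,2,3$, put
$$ \Vert a\Vert_l=\Big\Vert\Big(\big(\textstyle\sum_{i:\,i_l=k}|a_i|^2\big)^{1/2}\Big)_{k=1}^n\Big\Vert_G. $$
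Let $\phi_1,\phi_2,\phi_3$ be the functionals $s$, $t$, $s+t$ on $\K^2$. Their kernels are spanned by $v_1=(0,1)$, $v_2=(1,0)$ and $v_3=(1,-1)$. The space $F=(\K^2)^I$ with the norm $\max_l\Vert(\phi_l(z_i))_i\Vert_l$ is $3$-isomorphic to a subspace of $G(\ell_2^{3n^2})$. So its identity is a sum of operators $z \mapsto f_j(z)y_j$ which satisfy \eqref{equ} with the constant $4\Lambda$. Denote by $f_{j,i}$ and $y_{j,i}$ the components of $f_j$ and $y_j$, and put
$$ m_l(i)=\sum_j|f_{j,i}(v_l)|\,|\phi_l(y_{j,i})|. $$

For a functional $f$ on $\K^2$, at least two of the three numbers $|f(v_l)|$ are at least half of the largest one. The same holds for the numbers $|\phi_l(y)|$, $y \in \K^2$. Hence $|f(y)| \leq 8\sum_l|f(v_l)||\phi_l(y)|$. Taking traces gives $\sum_jf_{j,i}(y_{j,i})=2$, and so
\begin{equation} \label{eqlow}
m_1(i)+m_2(i)+m_3(i) \geq 1/4, \quad i \in I.
\end{equation}

Given non-negative $a,b \in \R^I$, apply \eqref{equ} to the vector $(\varepsilon_ia_iv_l)_i$ and the functional $z \mapsto \sum_i\varepsilon'_ib_i\phi_l(z_i)$, and average over independent signs $\varepsilon_i,\varepsilon'_i$. The inequalities of Khintchine and Cauchy-Schwarz yield
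\begin{equation} \label{equp}
\sum_ia_ib_im_l(i) \leq C\Lambda\,\Vert b\Vert_l^*\max_{l'\neq l}\Vert a\Vert_{l'}.
\end{equation}

Let $\alpha \geq 0$, $|\alpha|=1$ and $\rho=\Vert\alpha\Vert_G$, and let $\beta \geq 0$ be a norm-one functional on $G$ with $\beta(\alpha)=\rho$. Let $a$ and $b$ be copies of $\alpha$ and $\beta$ placed on a line parallel to the $l$-th axis. The right-hand side of \eqref{equp} is then at most $C\Lambda$. Averaging over the lines, we get $\int m_l\,d\pi^3 \leq C\Lambda/\rho$ for the probability $\pi(k)=\alpha_k\beta_k/\rho$. By \eqref{eqlow}, $\rho \leq C\Lambda$.

Next, let $a=b$ be a copy of $\alpha\otimes\alpha$ placed on a plane $i_l=\text{const}$. The right-hand side of \eqref{equp} is now at most $C\Lambda\rho$. So $\int m_l\,d\pi^3 \leq C\Lambda\rho$ for the probability $\pi(k)=\alpha_k^2$, and \eqref{eqlow} gives $1/\rho \leq C\Lambda$.
\end{proof}

\begin{lemma} \label{lemflat}
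Let $U$ have a normalized $1$-unconditional basis $(e_i)$, and suppose that $u(F) \leq \Lambda$ for all finite-dimensional $F \subset U$. Then, for every $k$, there is a subspace of $U$ whose $k$-dimensional subspaces are all $C\Lambda^5$-isomorphic to $\ell_2^k$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemthree}, there is $n_0 \leq C\Lambda^2$ such that $\ell_1^{n_0}(\ell_2^{3n_0^2})$ does not $4$-embed into $U$. This space $2$-embeds into $\ell_\infty^N$ for $N=5^{6n_0^3}$. Hence the sum of any $N$ disjointly supported vectors of norm at least $1$ has norm greater than $2$. By grouping, the sum of any $N^s$ such vectors has norm greater than $2^s$.

We first derive a quantitative form of Maurey's comparison of Gaussian and Rademacher sums. Let $x=\sum x(i)e_i$ be finitely supported. Assign the coordinates, independently and uniformly, to $N^{2s}$ classes. Fewer than $N^s$ classes carry a part of $x$ of norm at least $2^{-s}\Vert x\Vert$. Consequently, $\E\Vert\mathbf 1_Ax\Vert \leq 2^{1-s}\Vert x\Vert$ if the random set $A$ contains each coordinate independently with probability at most $N^{-2s}$.

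Let $\gamma_i$ be independent standard Gaussian variables over $\K$. For $t_s=C\sqrt{s\log N}$, the event $|\gamma_i|>t_s$ has probability at most $N^{-2s}$, and $|\gamma_i| \leq t_1+\sum_{s\geq 1}t_{s+1}\mathbf 1_{\{|\gamma_i|>t_s\}}$. Since $\log N \leq C\Lambda^6$, this gives the upper bound in
\begin{equation} \label{eqgauss}
\tfrac12\Vert x\Vert \leq \E\Big\Vert\sum_i\gamma_ix(i)e_i\Big\Vert \leq C\Lambda^3\Vert x\Vert.
\end{equation}
The lower bound follows from Jensen's inequality.

Let $y_1,y_2,\dots$ be successive normalized blocks, where $y_s$ has $N^s$ equal non-zero coordinates. All coordinates of a unit vector in $Y_s=\overline{\operatorname{span}}\{y_t : t \geq s\}$ are at most $2^{-s}$ in modulus. Fix $n$, and let $x_1,\dots,x_n \in Y_s$ be unit vectors with disjoint finite supports. Let $G$ be $\K^n$ with the $1$-unconditional norm
$$ \Vert\alpha\Vert_G=\E\Big\Vert\sum_{j=1}^n\sum_i\gamma_i\alpha_jx_j(i)e_i\Big\Vert. $$
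Put $m=3n^2$, take independent standard Gaussian vectors $g_i$ in $\ell_2^m$, and define
$$ Sz=\sum_{j=1}^n\sum_i\langle z_j,g_i\rangle x_j(i)e_i, \quad z \in G(\ell_2^m). $$
Then $\E\Vert Sz\Vert=\Vert z\Vert \geq \frac12\max_j|z_j|$. As a function of $(g_i)$, the number $\Vert Sz\Vert$ has Lipschitz constant at most
$$ \max_j|z_j|\,\sup_{f\in B_{U^*}}\Big(\sum_{j,i}|f(e_i)x_j(i)|^2\Big)^{1/2} \leq (2^{-s}n)^{1/2}\max_j|z_j|. $$
By Gaussian concentration and a net argument (see \cite{ms}), some realization of $S$ is a $2$-embedding, provided that $s$ is large enough in terms of $n$. Lemma~\ref{lemthree}, applied to the normalized basis of $G$, then gives $d(G,\ell_2^n) \leq C\Lambda^2$. By \eqref{eqgauss}, the span of $x_1,\dots,x_n$ is $C\Lambda^5$-isomorphic to $\ell_2^n$.

Finally, every $k$-dimensional subspace of $Y_s$ $2$-embeds into the span of at most $n(k)$ such vectors. To see this standard fact, approximate an Auerbach basis by finite combinations $v_1,\dots,v_k$ of the vectors $y_t$. Group the indices $t$ according to the approximate value of $(v_l(t)/v(t))_{l\leq k}$, where $v=\sum_l|v_l|$, and take the normalized restrictions of $v$ to the groups. So $Y_s$ has the required property for large $s$.
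\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
(1) Suppose that $X$ is poor in subspaces. We must show that it is a Hilbert space. By Lemmas \ref{lempoor}(b) and \ref{lemunc}(b), $X$ contains a $(1+\varepsilon)$-unconditional basic sequence for every $\varepsilon>0$. Block sequences inherit this constant. Hence Lemma~\ref{lempoor}(a) and \eqref{eqcompl} give
\begin{equation} \label{eqone}
u(F)=1 \quad \text{for every finite-dimensional } F \subset X.
\end{equation}

If $X$ is complex, put $Z=X$. If $X$ is real, use Lemma~\ref{lemunc}(b) to find complex spaces $M_n$ which, as real spaces, $(1+1/n)$-embed into $X$. Let $Z$ be their ultraproduct along a free ultrafilter. By Lemma~\ref{lempoor}(a), every finite-dimensional subspace of $X$ $(1+2/n)$-embeds into $M_n$. Exhausting a dense subspace of $X$ by such subspaces, we obtain a real-linear isometric embedding of $X$ into $Z$. Conversely, every finite-dimensional complex subspace $G$ of $Z$ embeds into $X$, as a real space, with constants arbitrarily close to $1$. By \eqref{eqone}, $u(G)=1$ over $\R$.

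In both cases, Lemma~\ref{lemherm} shows that Theorem~\ref{thmpencil} applies to $Z$. Therefore $\Vert x\Vert=\varphi(q_1(x),q_2(x))$ on $X$. The formula $|x|^2=q_1(x)^2+q_2(x)^2$ defines an equivalent Hilbert norm on $X$, and $q_1(x)^2=\langle Ax,x\rangle$ for a self-adjoint operator $0 \leq A \leq 1$. Let $t$ be a point of the essential spectrum of $A$. On the range of the spectral projection of a small neighbourhood of $t$, the ratio $\Vert x\Vert/|x|$ is uniformly close to $\varphi(\sqrt t,\sqrt{1-t})$.

So $X$ has subspaces whose distance to $\ell_2$ is arbitrarily close to $1$. Applying Lemma~\ref{lempoor}(a) to basic sequences in these subspaces, we see that every finite-dimensional subspace of $X$ is Euclidean. Thus $X$ is a Hilbert space.

(2) The space $X$ is $2K$-reproducing. By Lemma~\ref{lemunc}(a), it has a subspace $U_0$ with an $8K$-unconditional basis. Every finite-dimensional $F \subset X$ is $2$-complemented in some subspace of $X$, so $u(F) \leq 16K^2$ by \eqref{eqcompl}.

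Let $U$ be an $8K$-equivalent renorming of $U_0$ in which the basis is $1$-unconditional. Then Lemma~\ref{lemflat} applies to $U$ with $\Lambda=128K^3$. The distance of $X$ to any subspace of $U$ is at most $8K^2$. It follows that every finite-dimensional subspace of $X$ is $CK^{17}$-isomorphic to a Euclidean space. Taking a limit of the corresponding Euclidean norms along an ultrafilter, we get $d(X,\ell_2) \leq CK^{17}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corhom}]
A space which is not a Hilbert space has a separable subspace in which the parallelogram law fails. By Theorem~\ref{thmmain}(1), this subspace has continuum many mutually non-isometric subspaces. This proves the second assertion. The first follows, because a space isometric to all its subspaces is separable.
\end{proof}

\begin{thebibliography}{99}

\bibitem{anisca} R.~Anisca, \emph{The ergodicity of weak Hilbert spaces}, Proc. Amer. Math. Soc. 138 (2010), 1405--1413.

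\bibitem{bd} F.~F.~Bonsall and J.~Duncan, \emph{Numerical ranges of operators on normed spaces and of elements of normed algebras}, Cambridge Univ. Press, 1971.

\bibitem{bossard} B.~Bossard, \emph{A coding of separable Banach spaces. Analytic and coanalytic families of Banach spaces}, Fund. Math. 172 (2002), 117--152.

\bibitem{cuellar} W.~Cuellar Carrera, \emph{Non-ergodic Banach spaces are near Hilbert}, arXiv:1611.05500.

\bibitem{crf} W.~Cuellar Carrera, N.~de Rancourt and V.~Ferenczi, \emph{Local Banach-space dichotomies and ergodic spaces}, arXiv:2005.06458.

\bibitem{fr} V.~Ferenczi and C.~Rosendal, \emph{Ergodic Banach spaces}, Adv. Math. 195 (2005), 259--282.

\bibitem{gl} Y.~Gordon and D.~R.~Lewis, \emph{Absolutely summing operators and local unconditional structures}, Acta Math. 133 (1974), 27--48.

\bibitem{gowers1} W.~T.~Gowers, \emph{A new dichotomy for Banach spaces}, Geom. Funct. Anal. 6 (1996), 1083--1093.

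\bibitem{gowers2} W.~T.~Gowers, \emph{An infinite Ramsey theorem and some Banach-space dichotomies}, Ann. of Math. 156 (2002), 797--833.

\bibitem{gm} W.~T.~Gowers and B.~Maurey, \emph{The unconditional basic sequence problem}, J. Amer. Math. Soc. 6 (1993), 851--874.

\bibitem{kr} N.~J.~Kalton and B.~Randrianantoanina, \emph{Surjective isometries on rearrangement-invariant spaces}, Quart. J. Math. Oxford 45 (1994), 301--327.

\bibitem{kw} N.~J.~Kalton and G.~V.~Wood, \emph{Orthonormal systems in Banach spaces and their applications}, Math. Proc. Cambridge Philos. Soc. 79 (1976), 493--510.

\bibitem{kechris} A.~S.~Kechris, \emph{Classical descriptive set theory}, Springer, 1995.

\bibitem{ktj1} R.~Komorowski and N.~Tomczak-Jaegermann, \emph{Banach spaces without local unconditional structure}, Israel J. Math. 89 (1995), 205--226; erratum, ibid. 105 (1998), 85--92.

\bibitem{ktj2} R.~Komorowski and N.~Tomczak-Jaegermann, \emph{Subspaces of $\ell_2(X)$ and $\mathrm{Rad}(X)$ without local unconditional structure}, Studia Math. 149 (2002), 1--21.

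\bibitem{kurka} O.~Kurka, \emph{Zippin's embedding theorem and amalgamations of classes of Banach spaces}, Proc. Amer. Math. Soc. 144 (2016), 4273--4277.

\bibitem{lt} J.~Lindenstrauss and L.~Tzafriri, \emph{Classical Banach spaces I}, Springer, 1977.

\bibitem{ms} V.~D.~Milman and G.~Schechtman, \emph{Asymptotic theory of finite dimensional normed spaces}, Lecture Notes in Math. 1200, Springer, 1986.

\bibitem{os} E.~Odell and Th.~Schlumprecht, \emph{The distortion problem}, Acta Math. 173 (1994), 259--281.

\bibitem{rk} N.~de Rancourt and O.~Kurka, \emph{The ergodicity of Orlicz sequence spaces}, arXiv:2501.17756.

\end{thebibliography}

\end{document}
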